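# Translating solitons are singularity models of Lagrangian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joyce, Lee and Tsui asked whether their translating solitons, with small oscillation of the Lagrangian angle, arise as blow-ups of finite-time singularities. We show that they do, in every dimension $n\ge2$, for open sets of compact initial data with no symmetry. The singularities are the "teardrops" predicted by Joyce, whose tangent flow is a pair of planes meeting along a line. We also prove that tangent flows of this type are unique.

## 1. Introduction

Let $X$ be a compact Calabi–Yau manifold of complex dimension $n\ge 2$. Lagrangians in $X$ will be closed, immersed and graded: $\Omega|_L=e^{\mathrm i\theta}\mathrm{vol}_L$ for a real function $\theta$, the *phase*. A Lagrangian is *almost calibrated* if $\operatorname{osc}\theta<\pi$. For $\phi\in\mathbb R^m$ put
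$$\Pi_\phi=\operatorname{diag}(e^{\mathrm i\phi_j})\mathbb R^m,\qquad \gamma(\phi)=\pi-\textstyle\sum_j\phi_j,\qquad \mathcal A_m=\{\phi:\ \phi_j>0,\ \gamma(\phi)>0\}.$$
For $\phi\in\mathcal A_m$, Joyce, Lee and Tsui [JLT] constructed a self-expander $\mathcal E_\phi\subset\mathbb C^m$ asymptotic to $\Pi_0\cup\Pi_\phi$, and a translator $\mathcal T_\phi\subset\mathbb C^{m+1}$ with blow-down $(\Pi_0\cup\Pi_\phi)\times\mathbb R$. On both, the phase runs from $0$ to $-\gamma(\phi)$. They asked [JLT, Question 3.4]:

> Can the translating solitons with small Lagrangian angle oscillation in Corollary I arise as blow-ups of finite time singularities for Lagrangian mean curvature flow, particularly when $n=2$?

The question was taken up in [NT, HLS]. In his version of the Thomas–Yau programme, Joyce predicted that such *teardrop singularities* occur [J, Conjecture 3.33].

**Previous results.** Neves [N1, N2] showed that tangent flows are unions of special Lagrangian cones and that singularities do form. Almost calibrated singularities with identified models were constructed by Wood [Wo] and Stolarski–Su [SS] using symmetry, and by Székelyhidi [Sz] in compact Calabi–Yau surfaces. In all of these the model is special Lagrangian.

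Lotay–Schulze–Székelyhidi [LSS1] proved that suitable ancient flows whose blow-down is two planes meeting along a line are translators, and Yuan [Y] classified these translators. Neither result shows that they occur at a singularity. For rational flows of surfaces, uniqueness of tangent flows is known for two transverse planes [LSS2]. Both the existence of teardrop singularities and the uniqueness of their tangent flows are stated as open in [Sz].

**New results.** A transverse double point has *index one* if, after multiplying $\Omega$ by a unit constant, its tangent planes can be unitarily identified with $\Pi_0$ and $\Pi_\psi$, $\psi\in(0,\pi)^n$, with phases $0$ and $-\gamma(\psi)$. A *smooth blow-up* at $(x,T)$ is a properly immersed ancient flow that is a locally smooth limit of parabolic rescalings about points tending to $(x,T)$, by factors tending to infinity. This includes the usual Type II blow-ups.

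**Theorem 1.1.** *Let $L\subset X$ have a transverse double point of index one. Let $\phi\in\mathcal A_{n-1}$ and $\delta>0$. There are a Lagrangian $L'$, as close to $L$ as desired as a varifold, and a $C^\infty$ neighbourhood $\mathcal U$ of $L'$ with the following properties. (The neighbourhood is among all Lagrangian immersions if $n\ge3$, and among Hamiltonian deformations if $n=2$.)*

*Every $L_0\in\mathcal U$ has phase within $\delta$ of the smallest interval containing $\theta(L)$ and $-\gamma(\phi)$. Its mean curvature flow has a first singular time $T<\delta$. At each singular point $(x,T)$ there is $\phi'\in\mathcal A_{n-1}$ with $|\phi'-\phi|<\delta$ such that:*

*(a) the tangent flow is unique, has multiplicity one, and is congruent to $(\Pi_0\cup\Pi_{\phi'})\times\mathbb R$;*

*(b) non-flat smooth blow-ups exist, and each of them is $\mathcal T_{\phi'}$ up to a rigid motion and a dilation.*

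**Corollary 1.2.** *In every compact Calabi–Yau $n$-fold, $n\geq 2$, the translator $\mathcal T_\phi$ is a blow-up of a finite-time singularity for a dense set of $\phi\in\mathcal A_{n-1}$. In the abelian variety $(\mathbb C/(\mathbb Z+e^{\mathrm i\pi/n}\mathbb Z))^n$, such singularities form from initial data with arbitrarily small phase oscillation.*

*Proof.* For the first claim, take two Whitney spheres meeting transversely in a Darboux chart, and shift one grading by a multiple of $\pi$ to obtain index one. For the second, let $L$ be the special Lagrangian union of the images of $\mathbb R^n$ and $e^{\mathrm i\pi/n}\mathbb R^n$, and take $\gamma(\phi)$ and $\delta$ small. ∎

**Theorem 1.3.** *Suppose one tangent flow of a graded Lagrangian mean curvature flow in $X$ is a multiplicity-one union of two planes that meet along a line and have distinct phases. Then it is the only tangent flow at that point.*

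The phase condition is automatic for $n=2$. No exactness or rationality is assumed.

Both theorems rest on Theorem 3.1, which says that two planes with distinct phases cannot drift over any number of scales while the Gaussian area stays near 2. I borrow three ideas: separating sheets by functions of $\theta$ [LSS1], forcing a singularity by comparison with an expander [N2], and Perelman's device of examining the first time a curvature estimate fails.

The classification results that I use are stated in §4. One of them, [Y], is a recent preprint. It is not needed for Theorem 1.3, nor for the existence of teardrop singularities with translator blow-ups when $n=2$ (Remark 8.1). I do not address the Floer-theoretic part of Joyce's conjecture.

## 2. Gaussian estimates

Embed $X$ isometrically in $\mathbb R^N$. The flow has normal velocity $H+f=J\nabla\theta$, where $H$ is the Euclidean mean curvature and $f$ is bounded. Also $(\partial_t-\Delta)\theta=0$. The flows in any sequence below have common bounds for $|\theta|$ and for their area ratios, and constants may depend on these bounds.

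For $Y=(x_0,t_0)$ let $\mathcal P(Y,r)=B_r(x_0)\times(t_0-r^2,t_0]$. The *slice about $Y$ at scale $r$* is $\Sigma=r^{-1}(L_{t_0-r^2}-x_0)$, with measure
$$d\mu=(4\pi)^{-n/2}e^{-|x|^2/4}\,d\mathrm{vol}.$$
Put $\Theta(Y,r)=\mu(\Sigma)$. We identify $T_{x_0}X$ with $\mathbb C^n\subset\mathbb R^N$. Slices *converge* if the measures $(x,\theta)_*\mu$ converge weakly.

By Huisken's formula, $\Theta(Y,r)$ is nondecreasing in $r$ up to a factor $e^{Cr^2}$. So is the Gaussian integral of any nonnegative subsolution of the heat equation. Our scales tend to zero in $X$, so this factor is harmless. For noncompact flows in $\mathbb C^n$ see [LSS1, Appendix A]. We freely use compactness for Brakke flows, Allard's theorems and White's regularity theorem [Wh].

The slices $\Sigma_s$ at scales $r=r_0e^{-s/2}$ form the *rescaled flow*. On it $|f|\le Cr$. With $\Phi=H+x^\perp/2$ and $\mathcal L=\Delta-\frac12x\cdot\nabla$, its normal parametrization satisfies
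$$\partial_s\theta=\mathcal L\theta,\quad \mathcal Lx=\Phi-\tfrac x2,\quad(\partial_s-\mathcal L)x=\tfrac x2+f,\quad \partial_s\,d\mu=-\Phi\cdot(\Phi+f)\,d\mu.\tag{2.1}$$
The first variation formula reads
$$\int\big(\operatorname{div}_\Sigma V-\tfrac12V\cdot x+V\cdot\Phi\big)\,d\mu=0.\tag{2.2}$$

Let $p,h,z$ be the $L^2(\mu)$ norms of $\Phi$, $\nabla\theta$ and $|x|\Phi$. Differentiate the integrals of $1$, $\theta^2$ and $|x|^2$, using $|x^\perp|\le2|\Phi|+2|\nabla\theta|+Cr$ for the last. This gives
$$\int_0^Sp^2ds\le2\mu(\Sigma_0)-2\mu(\Sigma_S)+Cr_0^2,\qquad\int_0^S(p^2+h^2+z^2)\,ds\le C.\tag{2.3}$$

We also have
$$h^2\le C(p+p^2+r).\tag{2.4}$$
To see this, let $J_0$ be the complex structure at $x_0$, extended by zero to $\mathbb R^N$. Since $J\nabla\theta$ is normal,
$$|\nabla\theta|^2=J\nabla\theta\cdot(\Phi+f)+\tfrac12\nabla\theta\cdot J_0x+O(r|x|^2|\nabla\theta|).$$
As $J_0$ is skew, (2.2) with $V=\theta J_0x$ gives $\int\nabla\theta\cdot J_0x\,d\mu=O(p)$, and (2.4) follows.

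The next lemma is essentially [N1, Theorem A].

**Lemma 2.1.** *Slices with $r,p\to0$ subconverge to a finite sum of stationary integral cones with distinct constant phases, each of Gaussian mass at least 1. There is $\epsilon_A>0$ such that a limit with at least two phases and mass less than $2+\epsilon_A$ is a pair of Lagrangian planes.*

*Proof.* By (2.4), $\nabla\theta$, $H$ and $x^\perp$ tend to zero in $L^2(\mu)$. By the coarea formula we may assume that the weighted area of $\{\theta=c\}$ tends to zero for almost every $c$. The part between two such levels then converges to a stationary integral cone, whose mass is zero or at least 1. So the limiting distribution of $\theta$ has finite support. The last claim follows from Allard's theorem. ∎

**Lemma 2.2.** *If $\rho_i\to0$, $r_i/\rho_i\to0$ and $\limsup\Theta(Y_i,\rho_i)<2$, then $\operatorname{osc}_{\mathcal P(Y_i,r_i)}\theta\to0$.*

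*Proof.* By (2.3) there are slices about $Y_i$, at scales between $\sqrt{r_i\rho_i}$ and $\rho_i$, with $p\to0$. Any subsequential limit has at most one phase $c$. The monotonicity formula bounds $(\theta-c)^2$ at each point of the flow in $\mathcal P(Y_i,r_i)$ by a Gaussian integral over this slice, with centre tending to 0 and scale tending to 1. These integrals tend to zero. ∎

## 3. Two planes with distinct phases do not drift

**Theorem 3.1.** *Let $P=P_+\cup P_-$ be two Lagrangian subspaces of $\mathbb C^n$ with phases $\theta_+\ne\theta_-$ and $\dim(P_+\cap P_-)\le1$. Let $\Sigma^i_s$, $0\le s\le S_i$, be rescaled flows whose initial scales tend to zero. Suppose that*
$$\Sigma^i_0\to P,\qquad\liminf\mu(\Sigma^i_{S_i})\ge2.$$
*Then $\Sigma^i_{s_i}\to P$ for every choice of $s_i\in[0,S_i]$.*

Theorem 1.3 follows by starting at the scales that produce the given tangent flow, since the $S_i$ are arbitrary.

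The idea is that the sheets interact only where $\theta$ takes intermediate values, and this region is close to both planes. The interaction can therefore move each plane only through the direction of the common line. The Lagrangian condition then controls that motion.

**Step 0: set-up.** By (2.3), $\int_0^{S_i}p^2ds\to0$. For a test function $\zeta(x,\theta)$, (2.1) gives
$$\Big|\frac d{ds}\int\zeta\,d\mu\Big|\le C(p+p^2+h+h^2+r).$$
By (2.4), the slices therefore change by $o(1)$ over $s$-intervals of bounded length.

Metrize weak convergence, and suppose the theorem fails. Fix a small $\sigma>0$. After passing to a subsequence and decreasing $S_i$, we may assume that $S_i$ is the first time at which the distance to $P$ equals $\sigma$. Then $S_i\to\infty$.

Every limit of slices $\Sigma^i_{s_i}$ is also a limit of nearby slices with $p\to0$. It has mass 2 and, if $\sigma$ is small, at least two phases. By Lemma 2.1 it is a pair of planes $Q=Q_+\cup Q_-$ close to $P$. For $s_i\ge1$, White's theorem makes the convergence smooth, with multiplicity one, away from $Z=Q_+\cap Q_-$. We work on $[1,S_i]$ and show that $\Sigma^i_{S_i}\to P$, a contradiction.

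Let $\vartheta$ be the affine function of $\theta$ equal to $\pm1$ at $\theta_\pm$. We may assume $|\vartheta\mp1|<\frac14$ on each $Q_\pm$. For either sign, which we suppress, put
$$g=\max(\tfrac12\pm\vartheta,0)^2.$$
Let $\varpi^0$ be the orthogonal projection onto the span of the top $n$ eigenvectors of $\int g^2x\otimes x\,d\mu$. Along any sequence as above, this matrix converges to a positive multiple of the projection onto $Q_\pm$. So $\varpi^0$ is well defined and is $C^1$ in $s$. Put $u=x-\varpi^0x$ and
$$E^2=\int g^2|u|^2d\mu,\qquad D^2=\int\big(|\nabla g|^2|u|^2+g^2|\nabla u|^2+g^2|u|^2|\Phi|^2\big)d\mu.$$
Then $\sup_sE\to0$ and
$$\int g^2\,u\otimes\varpi^0x\,d\mu=0.\tag{3.1}$$

**Step 1: a spectral inequality.** *For every $\eta>0$ there is $C_\eta$ such that, for large $i$,*
$$E\le\eta(D+h)+C_\eta\,p\quad\text{on }[1,S_i].\tag{3.2}$$

Otherwise there are slices converging to some $Q$ with $E>\eta(D+h)$ and $p/E\to0$. Take the sign $+$ and let $w=gu/E$. Then $\|w\|_{L^2(\mu)}=1$, while $\nabla w$ and $|w|\Phi$ are bounded in $L^2(\mu)$.

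Formula (2.2) with $V=|w|^2x$ bounds $\int|x|^2|w|^2d\mu$. The Michael–Simon inequality bounds $|w|^2$ locally in $L^{n/(n-1)}$. So $|w|^2d\mu$ concentrates neither at infinity nor along $Z$.

Near compact subsets of $Q_-\setminus Z$ we eventually have $w=0$. Near compact subsets of $Q_+\setminus Z$, the function $g$ tends smoothly to a positive constant, and Rellich's theorem applies to $w$. We obtain a limit $w_\infty$ on $Q_+$ of norm 1. By (3.1), it is orthogonal to all linear functions.

Let $\zeta$ be a test function and $\xi\in Q_+$ a constant vector. Apply (2.2) to $\zeta\xi$ times a component of $w$. Since $\nabla w$ is bounded in $L^2$, small neighbourhoods of $Z$ contribute uniformly little. The limiting identity says that the gradient of $w_\infty$ on $Q_+\setminus Z$ is its distributional gradient on $Q_+$. Thus $w_\infty\in H^1(Q_+,\mu)$, even when $Z$ has codimension one.

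Now multiply $\mathcal Lu+u/2=(1-\varpi^0)\Phi$ by $g\zeta/E$ and integrate:
$$\frac1E\Big|\int\big(g\nabla u\cdot\nabla\zeta-\tfrac12gu\zeta\big)d\mu\Big|\le C\frac pE+C\frac hE\Big(\int_{\{g>0\}}|\nabla u|^2d\mu\Big)^{1/2}.$$
The right side tends to zero, because $h/E\le1/\eta$ and $\nabla u$ is bounded and tends to zero on the sheet over $Q_+$. Also $g\nabla u/E$ is bounded in $L^2$ and converges weakly to $\nabla w_\infty$ away from $Z$. Hence $\mathcal Lw_\infty+w_\infty/2=0$ on $Q_+$. This eigenspace of the Ornstein–Uhlenbeck operator consists of the linear functions, a contradiction.

**Step 2: integration in time.** The projection $\varpi^0$ minimizes $E$, so we may freeze it when differentiating $E^2$. We have $(\partial_s-\mathcal L)g^2=-3|\nabla g|^2$. Since $|\nabla u|\le C$, the cross term satisfies $|\nabla g^2\cdot\nabla|u|^2|\le Cg|u||\nabla\theta|$. For small $\eta$, (2.1) and (3.2) give
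$$(E^2)'\le-\tfrac12D^2+E^2+CEh+Cr\le-\tfrac14D^2+C\eta h^2+C'_\eta p^2+Cr.$$
Integrate, let $i\to\infty$, and then let $\eta\to0$. By (2.3) and (3.2), $\int(D^2+E^2)\,ds\to0$. Define
$$e=p+\sqrt r+\sum_\pm(D_\pm+E_\pm+E_\pm z),\qquad b=e+h+z.$$
Then $\int e^2ds\to0$ and $\int b^2ds\le C$, so
$$\int_1^{S_i}e\,b\,ds\to0.\tag{3.3}$$

**Step 3: the motion of the planes.** Let $\chi=\chi_\pm$ be a smooth function of $\vartheta$, with values in $[0,1]$, equal to 0 for $\pm\vartheta\le-\frac14$ and to 1 for $\pm\vartheta\ge\frac14$. Then $\chi\le Cg^2$. Put
$$m=\int\chi\,d\mu,\qquad M=\int\chi\,x\otimes x\,d\mu,$$
and let $\varpi$ be the projection onto the top $n$ eigenvectors of $M$. Uniformly in $s$, we have $m\to1$ and $M-2m\varpi\to0$. From $|(1-\varpi^0)M|\le CE$ we get $|\varpi-\varpi^0|\le CE$.

Let $\varpi_T$ be the projection onto the tangent plane of the slice. Then $|\varpi_T-\varpi^0|\le C|\nabla u|$, so $\int\chi|\varpi_T-\varpi|\,d\mu\le Ce$. Integration by parts gives $M=2\int\chi\varpi_T\,d\mu+O(h+p)$. The tangent plane at $x$ is within $Cr|x|$ of the set $\mathrm{Lag}$ of Lagrangian planes in $\mathbb C^n$. Therefore
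$$|M-2m\varpi|\le Cb,\qquad\operatorname{dist}(\varpi,\mathrm{Lag})\le Ce.\tag{3.4}$$

Write $\varpi^\perp=1-\varpi$, $\tilde u=\varpi^\perp x$, $v=\varpi x$ and $R=\varpi^\perp M'\varpi$. Apply (2.1), together with
$$\int\nabla(\chi\tilde u)\cdot\nabla v\,d\mu=\int\chi\tilde u\otimes(\tfrac12v-\varpi\Phi)\,d\mu.$$
The terms $\chi\tilde u\otimes v$ cancel, leaving
$$R=-\int\big(\chi''|\nabla\vartheta|^2\tilde u+2\nabla\chi\cdot\nabla\tilde u\big)\otimes v\,d\mu+\int\chi\tilde u\otimes\big(2\varpi\Phi-v\,\Phi\cdot(\Phi+f)\big)d\mu+O(r).$$

Since $|\tilde u|\le|u|+CE|x|$, the second integral is bounded by $C(Ep+(D+Ez)z+rp)\le Ceb$.

The first integrand is supported in $\{|\vartheta|\le\frac14\}$. There, for *both* signs, $g_\pm\ge\frac1{16}$ and $|\nabla g_\pm|\ge\frac12|\nabla\vartheta|$. Moreover $|\nabla\theta|\le|\Phi|+|x|/2+Cr$, so $\||x|\nabla\theta\|_{L^2(\mu)}\le C(1+z)$. Hence, for both signs,
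$$\int_{\{|\vartheta|\le1/4\}}\big(|\nabla\vartheta|^2|\tilde u_\pm|^2+|\nabla\tilde u_\pm|^2\big)d\mu\le Ce^2.$$
Now $|v_\pm|\le|x|$, whereas $|\varpi_\mp^\perp v_\pm|\le|\tilde u_+|+|\tilde u_-|$. The Cauchy–Schwarz inequality gives
$$|R_\pm|\le Ce(1+b),\qquad|R_\pm\varpi_\mp^\perp|\le Ceb.$$

The velocity of $\varpi$ in the Grassmannian is $B=\varpi^\perp\varpi'\varpi$. Differentiating $\varpi^\perp M\varpi=0$ gives
$$R=2mB+[B,M-2m\varpi].$$
So $|B|\le C|R|$. By (3.4), the commutator is at most $Ce(1+b)\min(1,b)\le Ceb$. We conclude that
$$|B_\pm|\le Ce(1+b),\qquad|B_\pm\varpi_\mp^\perp|\le Ceb.\tag{3.5}$$

**Step 4: conclusion.** Let $Q$ be a subsequential limit of $\Sigma^i_{S_i}$. If $P$ is transverse, (3.5) gives $|B_\pm|\le Ceb$. Then $Q=P$ by (3.3).

Suppose that $P_+\cap P_-$ is a line. For any pair of $n$-planes near $P$, the operator $\varpi_\pm\varpi_\mp^\perp\varpi_\pm$ on the range of $\varpi_\pm$ has exactly one small eigenvalue. Its unit eigenvector $\xi_\pm$ can be chosen to depend smoothly on the pair. Let $\mathcal D$ be the bundle of tangent vectors $(B_+,B_-)$ for which $B_\pm$ vanishes on $\xi_\pm^\perp$. By (3.5), the velocity of $(\varpi_+,\varpi_-)$ is within $Ceb$ of $\mathcal D$.

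Let $\Lambda=\mathrm{Lag}\times\mathrm{Lag}$. A pair in $\Lambda$ is unitarily equivalent to some $(\Pi_0,\Pi_\psi)$, so $\xi_+$ and $\xi_-$ span the same complex line. Tangent vectors to $\mathrm{Lag}$ are $J$ times symmetric maps. Hence
$$\mathcal D\cap T\Lambda=\{B_\pm=c_\pm\,J\xi_\pm\otimes\xi_\pm\}.$$
This bundle has constant rank two, and it generates the separate rotations of the two planes in that complex line. These rotations preserve
$$\Psi_0=(\varpi_+-\xi_+\otimes\xi_+,\ \varpi_--\xi_-\otimes\xi_-).$$

Choose a complement to $T\Lambda$ that contains a complement of $\mathcal D\cap T\Lambda$ in $\mathcal D$. Compose $\Psi_0|_\Lambda$ with the associated tubular retraction. This gives a smooth map $\Psi$ near $P$ whose differential annihilates $\mathcal D$ at points of $\Lambda$. By (3.4) and (3.5),
$$\Big|\frac d{ds}\Psi(\varpi_+,\varpi_-)\Big|\le Ceb+C\min(1,e)\,e(1+b)\le Ceb.$$
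By (3.3), $\Psi_0(Q)=\Psi_0(P)$. So $Q_\pm$ is obtained from $P_\pm$ by rotating the common line, within its complex span, through a small angle $c_\pm$.

Finally,
$$\frac d{ds}\operatorname{tr}(\varpi_+\varpi_-^\perp)=2\sum_\pm\operatorname{tr}(B_\pm\varpi_\mp^\perp)=O(eb),\qquad\frac d{ds}\int\theta\,d\mu=O(p^2+r^2).$$
The trace is the sum of the squared sines of the principal angles, so the first identity gives $c_+=c_-$. The second gives $c_++c_-=0$. Thus $Q=P$. ∎

## 4. The model flows

We recall the formulas of [JLT, Theorems C, D and Corollary I], with $\alpha=\frac12$. Given $a_1,\dots,a_m>0$, set
$$W(y)=|y|\Big(e^{y^2/2}\prod_j(1+a_jy^2)-1\Big)^{-1/2}.$$
Define $w_j(y)$ and $\theta(y)$ by $|w_j|^2=a_j^{-1}+y^2$, $|w_j|^2(\arg w_j)'=W$ and $\theta'=-W/2$, with $\arg w_j$ and $\theta$ vanishing at $-\infty$. Put $\phi_j=\arg w_j(+\infty)$. Then
$$\mathcal E_\phi=\{(x_jw_j(y))_j:|x|=1\},\qquad\mathcal T_\phi=\big\{\big((x_jw_j(y))_j,\ \tfrac12(y^2-|x|^2)-2\mathrm i\theta(y)\big):x\in\mathbb R^m\big\}.$$
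The map $a\mapsto\phi$ is a bijection onto $\mathcal A_m$. The family $\sqrt t\,\mathcal E_\phi$ is a mean curvature flow. The expander is exact, approaches its cone exponentially fast, and has distance $\min a_j^{-1/2}$ from the origin.

Both solitons satisfy
$$|A|\le K|H|,\qquad K=C(m)(1+\max_j a_j).\tag{4.1}$$
Indeed, consider the symmetric cubic form $c=\langle A(\cdot,\cdot),J\,\cdot\rangle$. The level sets of $y$ lie in Lagrangian planes and are orthogonal to $\partial_y$. For parameter vectors $v,v',v''$ tangent to a level set, direct differentiation gives
$$c(v,v',v'')=0,\qquad c(v,v',\partial_y)=W\,v\cdot v',\qquad c(v,\partial_y,\partial_y)=0.$$
The image of $v$ has squared length at least $|v|^2/\max a_j$, and $\langle H,J\partial_y\rangle=-W/2$. The remaining component of $c$ is determined by the trace. This proves (4.1).

**Lemma 4.1.** *There is $\epsilon_0(n,K)>0$ with the following property. If a smooth proper graded flow in $\mathcal P(Y,3)\subset\mathbb C^n\times\mathbb R$ has $|A|(Y)=1$ and $|A|\le K|H|$, then $\operatorname{osc}_{\mathcal P(Y,3)}\theta>\epsilon_0$.*

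*Proof.* Point picking gives $Y'$ with $k=|A|(Y')\ge1$ and $|A|\le2k$ on $\mathcal P(Y',1/k)\subset\mathcal P(Y,2)$. Interior estimates give $|\nabla^2\theta|\le Ck^2$ on $\mathcal P(Y',1/(2k))$, while $|\nabla\theta|(Y')\ge k/K$. Follow a geodesic of length a small multiple of $1/(Kk)$ in the direction of $\nabla\theta$. ∎

We use three known classification results.

**(K1)** [LLS, Proposition 4.1], [LSS1, Theorem 1.1]. Consider a smooth, properly immersed, exact, almost calibrated ancient flow in $\mathbb C^n$ with bounded area ratios. Suppose one blow-down is a static multiplicity-one pair of planes with distinct phases. If the planes are transverse, the flow is a union of planes. If they meet along a line, it is a translator.

**(K2)** [Y, Theorem 1.1]. Let $M\subset\mathbb C^n$ be a complete, connected, properly embedded, exact, almost calibrated translator with $|H|$ uniformly continuous. Suppose that $\rho^{-1}M\to(\Pi_0\cup\Pi_\phi)\times\mathbb R$ as varifolds when $\rho\to\infty$, where $\phi\in\mathcal A_{n-1}$ and the planes have phases $0$ and $-\gamma(\phi)$. Then $M=\mathcal T_\phi$ up to a rigid motion and a dilation.

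**(K3)** [LN, Theorem B] for $m=2$, [IJS, Theorem 1.2] for $m\ge3$. Let $\phi\in\mathcal A_m$, with $\phi_1\ne\phi_2$ if $m=2$. A properly embedded, exact, graded Lagrangian with $H=x^\perp/2$, asymptotically conical to $\Pi_0\cup\Pi_\phi$ at a rate less than 2, is congruent to $\mathcal E_\phi$.

**Lemma 4.2.** *Let $\mathcal M$ be a non-flat flow as in (K1). Suppose all its blow-downs equal one pair $Q$ of planes with distinct phases, meeting in dimension at most one. Suppose also that $\operatorname{osc}_{\mathcal P(Y,4/|A|(Y))}\theta\ge\epsilon_0$ whenever $A(Y)\ne0$. Then the planes meet along a line. If $Q$ is congruent to the graded pair in (K2), then $\mathcal M$ is $\mathcal T_\phi$ up to a rigid motion and a dilation.*

*Proof.* The flow is connected, since otherwise each component would have Gaussian density 1 at infinity and be a plane. By (K1), the planes meet along a line and $\mathcal M$ translates with some velocity $V\neq0$. It is embedded, since a double point would give equality in the monotonicity formula and make $\mathcal M$ a translate of $Q$.

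By [JLT, Proposition 2.5], $\theta+\langle JV,x\rangle$ is constant. So the oscillation hypothesis gives $|A|\le8|V|/\epsilon_0$, and $\nabla H$ is bounded. Thus $|H|$ is uniformly continuous. This holds for the extrinsic distance too: if two sheets approached each other, a limit of translates would have a double point and be flat.

By White's theorem, the convergence of the blow-downs extends smoothly to the final time away from the common line. With the area bounds, this gives $\rho^{-1}M_t\to Q$ as varifolds. Now apply (K2). ∎

From now on fix $\phi\in\mathcal A_{n-1}$. In proving Theorem 1.1 we may assume that its entries are distinct. Let $\gamma=\gamma(\phi)$, and let
$$P=(\Pi_0\cup\Pi_\phi)\times\mathbb R$$
have phases $0$ and $-\gamma$. Its *axis* is $\mathbb Re_n$. Write $z_n=x_n+\mathrm iy_n$.

**Lemma 4.3.** *Let $M_t$, $0<t<t_2$, be a smooth, properly embedded, exact, almost calibrated flow in $\mathbb C^n$ with bounded area ratios. Suppose $M_t\to P$ as $t\downarrow0$, smoothly and with multiplicity one away from the axis. Then $M_t=\sqrt t\,\Gamma\times\mathbb R$, with $\Gamma$ congruent to $\mathcal E_\phi$.*

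*Proof.* The monotonicity formula for $y_n^2$ gives $y_n\equiv0$. So $Je_n$ is normal, $e_n$ is tangent, and $M_t=\Gamma_t\times\mathbb R$ with $\Gamma_t\subset\mathbb C^m$, $m=n-1$.

By pseudolocality [CY, INS] and scaling, there is $R$ such that outside $B_{R\sqrt t}$ the flow $\Gamma_t$ is a graph over $\Pi_0\cup\Pi_\phi$, with $|\nabla^jA|\le C_j|x|^{-1-j}$. Integrating in time, the graph has height $O(t/|x|)$ and slope $O(t/|x|^2)$. Thus it is asymptotically conical at rate 0, and $|x^\perp|\le Ct/|x|$.

An almost calibrated Lagrangian in $\mathbb C^m$ has no closed component. If $m\ge2$, then $\Gamma_t$ is connected. Otherwise each component would emerge from one plane and remain that plane, contradicting embeddedness. If $m=1$, there are two arcs.

On each component, let $\beta$ be a primitive of $\sum(x_jdy_j-y_jdx_j)$. Then $\nabla\beta=Jx^\perp$, and we can normalize $\beta$ so that $\beta+2t\theta$ solves the heat equation [N1]. Intrinsic balls of radius $r$ in an almost calibrated Lagrangian have volume at least $cr^m$ [N1, §7]. With the area bounds, this shows that the part of the component in $B_{R\sqrt t}$ has intrinsic diameter at most $C\sqrt t$. Hence
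$$\operatorname{osc}_{B_\rho}(\beta+2t\theta)\le Ct\big(1+\log_+(\rho/\sqrt t)\big).$$
Apply the monotonicity formula to $(\beta+2t\theta-c_{t'})^2$ from time $t'$, for suitable constants $c_{t'}$, and let $t'\downarrow0$. It follows that $\beta+2t\theta$ is constant. Therefore $H=x^\perp/(2t)$.

For $m\ge2$, apply (K3). For $m=1$, the two disjoint arcs are not straight. By uniqueness for the expander ODE they are given by the formulas above, and the phase change $\gamma$ fixes their opening angle. ∎

## 5. The initial data

We use the following standard consequence of pseudolocality and uniqueness [CY], [INS, Theorem 1.5].

**(PL)** Suppose that rescaled initial data converge locally smoothly to an expander $\mathcal E_\psi$, or to a union of at most two planes that are disjoint or transverse. Then the flows converge locally smoothly to the expanding or static flow, on bounded time intervals on which they exist.

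Indeed, pseudolocality bounds the curvature for a definite time, uniqueness identifies the limit, and one repeats. At a transverse double point, apply pseudolocality first on a surrounding annulus and then to each sheet inside it.

Append $a_n=1/i$ to the parameters $a_1,\dots,a_{n-1}$ of $\mathcal E_\phi$. This gives expanders $\mathcal E^i\subset\mathbb C^n$. By dominated convergence their angles $(\phi^i,\alpha_i)$ tend to $(\phi,0)$. Put $\eta_i=\tan\alpha_i$.

One constant $K$ works in (4.1) for all of $\mathcal E^i$, $\mathcal E_\phi\times\mathbb R$ and $\mathcal T_\phi$. Fix $\epsilon_0<\gamma$ as in Lemma 4.1. Fix $d>0$ such that all these expanders miss $B_{2d}$. We will prove the following condition at all points $Y=(x,t)$ of our flows:

**(R)** If $|A|(Y)\ge6/\sqrt t$, then $\operatorname{osc}_{\mathcal P(Y,\,3/|A|(Y))}\theta>\epsilon_0$.

It rules out non-flat special Lagrangian blow-ups.

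**Turning the planes.** Take a Darboux chart at the given double point $o$, unitary at $o$. Cutting off potentials makes the two sheets planar near $o$, by a $C^1$-small change. Adding a cut-off quadratic potential then replaces a planar sheet, in a smaller ball, by any nearby Lagrangian plane.

Repeat this finitely often along the segment from $\psi$ to $(\phi,0)$, on which the phase varies linearly. One last step gives a smoothly convergent sequence of immersions whose sheets near $o$ are $\Pi_0$ and $\Pi_{(\phi^i,\alpha_i)}$, still with index one. They are close to $L$ as varifolds, and their phases lie within $\delta/2$ of the required interval. After small perturbations away from $o$, each has only transverse double points.

**Bending one sheet.** Fix $F\in C^\infty(\mathbb R^n)$ equal to $x_n^2/2$ outside $B_1(2e_n)$, whose restriction to the axis is a Morse function with two critical points in that ball. Call the first of them $q$. Put
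$$S^i=\operatorname{diag}(e^{\mathrm i\phi^i_1},\dots,e^{\mathrm i\phi^i_{n-1}},1)\,\{x+\mathrm i\eta_i\nabla F(x):x\in\mathbb R^n\}.$$
This agrees with $\Pi_{(\phi^i,\alpha_i)}$ near 0 and outside a compact set. By the implicit function theorem, for large $i$ it meets $\Pi_0$ in exactly three points, transversely: at 0, and near the two critical points.

Rescale $X$ by $1/\ell_i$, where $\ell_i$ is very small, and replace the second sheet near $o$ by $S^i$. From now on we use the rescaled metric, and $B_R$ is centred at $o$.

**Opening a neck.** Replace the cone at $o$ by $\varepsilon_i\mathcal E^i$, cutting off its exponentially small potentials at radius $\sqrt{\varepsilon_i}$. The gradings match because the index is one. Choose $\varrho_i$ so large that, outside $B_{\varrho_i}$, the expander $\mathcal E^i$ is $1/i$-close to its cone in both the ordinary and the scale-invariant $C^i$ norms. Put $\lambda_i=i\varrho_i\varepsilon_i$. Let $\mathcal U_i$ be a small neighbourhood of the resulting Lagrangian, of the kind in Theorem 1.1.

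The area ratios are bounded uniformly in $i$. For the neck this holds because $\mathcal E^i$ flows out of two planes.

For each $i$ we choose, in this order, a large radius $R_i\ge i/\eta_i$, then $\ell_i$, then $\varepsilon_i$, then $\mathcal U_i$. We require $\ell_iR_i^2\to0$ and $\lambda_i/\eta_i\to0$. Let $L^i_t$, $t<T_i$, be the maximal flows from arbitrary $L^i_0\in\mathcal U_i$.

**Lemma 5.1.** *The choices can be made so that the following hold.*

*(I) Let $x_i\in B_{2R_i}$ and $0<r_i\le1$. Suppose that $r_i/\lambda_i$ is bounded away from zero, or that $|x_i|\ge\frac12$. Then $r_i^{-1}(L^i_0-x_i)$ subconverges either to a translate of $P$, smoothly away from its axis, or smoothly to at most two disjoint planes. The limit has Gaussian mass at most 2, with equality only for $P$.*

*(II) For $t<\min(T_i,1)$, we have $|A|\le1$ outside $B_{R_i}$. Also $L^i_t\cap B_{2R_i}$ is exact, with phase in $[-\gamma-o(1),o(1)]$.*

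*(III) We have $T_i>\lambda_i^2$. For $t\le\lambda_i^2$, condition (R) holds and $\operatorname{dist}(o,L^i_t)>d\sqrt t$.*

*Proof.* Statement (I) follows from the construction: outside $B_{\lambda_i/i}$ the two sheets become flat and parallel to the planes of $P$.

For (II), fix $i$ and let $R\to\infty$ and $\ell\to0$. Around points outside $B_R$, the initial data subconverge to at most two transverse planes. By (PL) we can arrange that $|A|+|\nabla A|\le1/i$ outside $B_{R_i}$ for $t<\min(T_i,1)$. Consequently the piece initially in $B_{3R_i}$ stays in $B_{4R_i}$, and it accounts for all of $L^i_t\cap B_{2R_i}$.

This piece is $S^{n-1}$ times an interval. It is initially exact, by simple connectivity if $n\ge3$ and by construction if $n=2$. It stays exact because the flow is Hamiltonian. Its boundary phase changes by $o(1)$, so the maximum principle gives the phase bound.

For (III), fix $i$ and $\ell_i$, let $\varepsilon\to0$, and rescale by $1/\varepsilon$ about arbitrary points. The time interval becomes $[0,i^2\varrho_i^2]$. By (PL), the limits are planes or translates of $\sqrt{1+t}\,\mathcal E^i$. This bounds the curvature and gives the distance estimate. A sequence of failures of (R) would converge to a point contradicting Lemma 4.1.

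Both compactness arguments allow sufficiently small perturbations of the initial data. This fixes $\mathcal U_i$. ∎

It suffices to prove the conclusions of Theorem 1.1 for $L^i_0$ with $i$ large. Since the sequence is arbitrary, they then hold on all of some $\mathcal U_i$.

## 6. Proof of condition (R)

Lemma 2.2 has the following consequence. If (R) holds at points $Y_i$, and the scales $\rho_i\le\sqrt{t(Y_i)}$ tend to zero in the original metric, then
$$\rho_i|A|(Y_i)\to\infty\quad\Longrightarrow\quad\liminf\Theta(Y_i,\rho_i)\ge2.\tag{6.1}$$

**Proposition 6.1.** *Let $Y_i=(x_i,t_i)$ with $x_i\in B_{R_i}$ and $\lambda_i^2\le t_i<\min(T_i,1)$. Suppose (R) holds before time $t_i$. Let $r_i>0$ satisfy $t_i/r_i^2\to\tau\in[1,\infty]$. If $\tau=\infty$, assume also that $\operatorname{osc}_{\mathcal P(Y_i,4r_i)}\theta\ge\epsilon_0$. Then the rescalings by $1/r_i$ about $Y_i$ subconverge on $(-\tau,0)$ to one of the following:*

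1. *a static union of at most two planes;*
2. *the translator $\mathcal T_\phi$, up to a rigid motion and a dilation;*
3. *a translate of a flow that equals $P$ up to a finite time $t_1\in[-\tau,0)$, and equals $\sqrt{t-t_1}\,\Gamma\times\mathbb R$ afterwards, with $\Gamma$ congruent to $\mathcal E_\phi$.*

*If $\tau<\infty$, the limit starts from the limit of the initial data. The convergence is smooth, with multiplicity one, near every point of density less than 2, up to and including time 0.*

*Proof.* Let $\mathcal M$ be a Brakke limit. By (I) and monotonicity, its Gaussian ratios are at most 2. By (6.1), the rescaled curvatures stay bounded near any point of density less than 2. There the convergence is smooth and $\mathcal M$ is embedded. By (II), its smooth part is exact and almost calibrated.

Suppose $\tau<\infty$. If the initial data converge to at most two disjoint planes, (PL) gives case 1. Otherwise $\mathcal M$ starts from a translate of $P$, smoothly away from the axis by pseudolocality.

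Suppose $\tau=\infty$. Lemma 2.2 gives $\liminf\Theta(Y_i,\rho_i)\ge2$ whenever $\rho_i\le\sqrt{t_i}$ and $\rho_i/r_i\to\infty$. In particular, by (I), the slices at scale $\sqrt{t_i}$ converge to $P$. By Theorem 3.1, so do the slices at all such scales $\rho_i$. A diagonal argument shows that every blow-down of $\mathcal M$ is $P$.

In both situations, a point of density 2 makes $\mathcal M$ self-similar before that point, and hence a static translate of $P$ until then. Let $t_1$ be the supremum of the times of such points, with $t_1=-\tau$ if there are none.

- If $t_1=0$, we are in case 1.
- If $t_1=-\infty$, the flow is smooth and ancient. Either it is flat, or (R) passes to the limit and Lemma 4.2 gives case 2.
- Otherwise $\mathcal M$ is smooth and embedded after $t_1$, and smooth across time $t_1$ away from the axis. Lemma 4.3 gives case 3. ∎

**Proposition 6.2.** *For large $i$, condition (R) holds for all $t<\min(T_i,1)$.*

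*Proof.* Failure of (R) is a closed condition. If the claim is false, there are first points of failure $Y_i=(x_i,t_i)$ along a subsequence. By (II) and (III), $x_i\in B_{R_i}$ and $t_i\ge\lambda_i^2$. Put $r_i=1/|A|(Y_i)\le\sqrt{t_i}/6$, so that
$$\operatorname{osc}_{\mathcal P(Y_i,3r_i)}\theta\le\epsilon_0.\tag{6.2}$$
If $t_i/r_i^2\to\infty$, then (R) at points just before $Y_i$ gives $\operatorname{osc}_{\mathcal P(Y_i,4r_i)}\theta\ge\epsilon_0$. So Proposition 6.1 applies.

By (6.2) and (R) at earlier times, $|A|\le3/r_i$ on $\mathcal P(Y_i,r_i)$. Hence the limit has $|A|=1$ at the origin, which excludes case 1.

In case 3 with $t_1>-9$, the axis must miss $B_3$, since otherwise (6.2) would give $\gamma\le\epsilon_0$. So in cases 2 and 3 the convergence is smooth throughout $\mathcal P(0,3)$, and the limit satisfies $|A|\le K|H|$ there. Now (6.2) contradicts Lemma 4.1. ∎

## 7. A singularity forms

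Fix $\rho\in(0,\frac12)$ such that $q$ is the only critical point of $F|_{\mathbb Re_n}$ in $\overline{B_\rho(q)}$. We show that the double point near $q$ cannot leave this ball, whereas a smooth flow would become embedded there.

**Lemma 7.1.** *There is $t_*\in(0,1)$ such that, for large $i$, the flow has no multiple point on $\partial B_\rho(q)$ at any time $t\le t_*$ with $t<T_i$.*

*Proof.* There is none at $t=0$. Suppose that $Y_i=(x_i,t_i)$ are such points and $x_i\to x_\infty$. Their density is at least 2. By (I), the slices at scale $\sqrt{t_i}$ converge to $P$. In particular $x_\infty=q\pm\rho e_n$, so $\kappa=\partial_nF(x_\infty)\ne0$.

Apply Theorem 3.1 down to scales at which the slice is close to the union of the tangent planes at $Y_i$. It shows that there are exactly two sheets through $Y_i$, with phases tending to $0$ and $-\gamma$.

Extend the Darboux coordinate $y_n$ to $X$, using a cutoff fixed before rescaling, and set
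$$w=\frac{y_n}{\eta_i}+\frac{\kappa\,\theta}{\gamma}.$$
The Hessian of $y_n$ is $O(\ell_i)$, so $(\partial_t-\Delta)w=O(\ell_i/\eta_i)=o(1)$.

Initially, away from the neck, $w=o(1)$ on the sheet $\Pi_0$ and $w=\partial_nF-\kappa+o(1)$ on $S^i$. On the neck $w$ is bounded, since $\lambda_i/\eta_i\to0$. Thus $|w|\le C|x-x_\infty|+o(1)$ on $L_0^i\cap B_{4R_i}$. Outside that ball $|w|\le C|x|/\eta_i\le C|x|^2$, which contributes $o(1)$ to the Gaussian integral.

By the monotonicity formula, the sum of $w^2$ over the two sheets at $Y_i$ is at most $Ct_*+o(1)$, with $C$ independent of $t_*$. But the two values of $w$ differ by $|\kappa|+o(1)$, so this sum is at least $\kappa^2/2-o(1)$. This is impossible if $t_*$ is small. ∎

**Proposition 7.2.** *For large $i$, we have $T_i\le t_*$.*

*Proof.* Suppose $T_i>t_*$ along a subsequence. We first claim that, for large $i$,
$$\operatorname{dist}(o,L^i_t)>d\sqrt t\quad\text{for all }t\le t_*.$$
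Otherwise let $t_i$ be the first time of equality. By (III), $t_i\ge\lambda_i^2$. Apply Proposition 6.1 with $Y_i=(o,t_i)$ and $r_i=\sqrt{t_i}$, and shift time to $[0,1]$. The limit starts from $P$ and avoids $B_{d\sqrt t}$ at each time $t>0$. It must therefore be $\sqrt t\,\Gamma\times\mathbb R$, with no waiting time. At time 1 this flow has distance at least $2d$ from the origin, contradicting the choice of $t_i$. This proves the claim.

The same argument with $t_i=t_*$ shows that $L^i_{t_*}$ subconverges locally smoothly, with multiplicity one, to $\sqrt{t_*}\,\Gamma\times\mathbb R$. So it has no double points in $B_\rho(q)$.

However, $L^i_0$ has exactly one double point in that ball, and it is transverse. The flow is a regular homotopy, with no multiple points on the boundary sphere by Lemma 7.1. Such a homotopy preserves the number of double points in the ball modulo 2. This is a contradiction. ∎

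In the original metric the singular time is at most $\ell_i^2$, which is less than $\delta$ for large $i$.

## 8. Identification of the singularity

By Propositions 6.2 and 7.2, condition (R) holds up to the singular time. By (II), all singular points lie in $\overline{B_{R_i}}$.

Let $Y$ be a singular point of one of these flows. Choose points $Y_k\to Y$ with $|A|(Y_k)\to\infty$, and apply (6.1) with scales tending to zero sufficiently slowly. This shows that the density at $Y$ is at least 2.

Now choose any singular point for each $i$. By (I) and (III), the slices about these points at scale $\sqrt{T_i}$ converge to $P$. By Theorem 3.1, the slices at all smaller scales converge to $P$ as well, uniformly in the scale.

So for large $i$, Lemma 2.1 shows that every singular point $Y$ has a tangent flow that is a multiplicity-one pair of planes $Q$. The planes and their phases are as close to those of $P$ as we wish. By Theorem 3.1 applied to $Q$, this tangent flow is unique.

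Fix such an $i$ and $Y$. Point picking gives $Y_k\to Y$ with $|A|(Y_k)\to\infty$ and
$$|A|\le2|A|(Y_k)\quad\text{on }\mathcal P(Y_k,k/|A|(Y_k)).$$
Hence non-flat smooth blow-ups exist.

Let $\mathcal M$ be any non-flat smooth blow-up at $Y$. By (II) it is exact and almost calibrated. After a translation in space-time and a dilation, it is obtained from points $Y_k\to Y$ at scales $r_k=1/|A|(Y_k)$.

At scales tending to zero sufficiently slowly, the slices about $Y_k$ converge to $Q$. By (6.1), $\liminf\Theta(Y_k,\rho_k)\ge2$ whenever $\rho_k\to0$ and $\rho_k/r_k\to\infty$. Theorem 3.1 and a diagonal argument now show that every blow-down of $\mathcal M$ is $Q$.

Condition (R) gives the oscillation hypothesis of Lemma 4.2, so the planes of $Q$ meet along a line. Since $Q$ is close to $P$, it is congruent to $(\Pi_0\cup\Pi_{\phi'})\times\mathbb R$ for some $\phi'\in\mathcal A_{n-1}$ with $|\phi'-\phi|<\delta$, and its phases differ by $\gamma(\phi')$. Lemma 4.2 identifies $\mathcal M$ with $\mathcal T_{\phi'}$. This proves Theorem 1.1. ∎

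**Remark 8.1.** When $n=2$, the cones in Lemma 2.1 are complex after a hyperkähler rotation, so one of mass less than 2 is a plane. White's theorem then gives (6.1) without condition (R), and Proposition 6.2 can be omitted. Section 7 uses only the case $\tau<\infty$ of Proposition 6.1. Thus for $n=2$, Theorem 1.1 holds without (K2) or (K3) if "$\mathcal T_{\phi'}$" in (b) is replaced by "a non-flat translator whose blow-down is the tangent flow".
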